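\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemma}[theo]{Lemma}
\newcommand{\Remark}{\medskip\noindent{\em Remark.} }
\newcommand{\R}{\mathbf R}
\newcommand{\C}{\mathbf C}
\newcommand{\T}{\mathbf T}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\id}{\mathrm{id}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\curl}{\mathrm{curl}\,}
\newcommand{\dv}{\mathrm{div}\,}
\newcommand{\lip}[1]{[\![#1]\!]}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}

\title{Complex Diophantine tori and absolute continuity for periodic operators in dimension three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that a selfadjoint periodic elliptic operator of second order on $\R^3$, with analytic coefficients, has purely absolutely continuous spectrum as soon as its leading coefficient matrix is close, up to a scalar factor, to a constant matrix. No symmetry or genericity is assumed. The scalar factor and the lower order terms may be arbitrarily large. We obtain the same conclusion for the Maxwell operator in weakly modulated birefringent media. The proof uses a closed family of complex Diophantine tori, which controls the Floquet operator at a large complex quasimomentum.
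\end{abstract}

\section{Introduction and statement of main results}

Whether a periodic elliptic operator can have an eigenvalue, that is, a flat band, is a basic question of Floquet theory. Following the work of Thomas~\cite{Th} on $-\Delta+V$, absolute continuity of the spectrum has been established for magnetic Schr\"odinger operators in all dimensions~\cite{So}, for planar operators with variable leading coefficients~\cite{Mo1},~\cite{ShSo}, and for the Maxwell operator in isotropic media~\cite{Mo2}. See also~\cite{BS},~\cite{KL}. That it holds for all selfadjoint scalar elliptic operators of second order with smooth periodic coefficients is Conjecture 6.13 in Kuchment's survey~\cite{Ku2}.

In dimension three and higher, the known cases with a variable anisotropic leading term rely on a special structure: a reflection symmetry in~\cite{Fr}, or a metric conformal to a product with a line in~\cite{KU}. Flat bands have recently been excluded for generic leading coefficients in~\cite{Gen}, where the general problem is listed as open, and they do occur for H\"older continuous coefficients~\cite{Fi}. To our knowledge they have not been excluded on any open set of leading coefficients, even on a small analytic neighborhood of a constant matrix. This paper settles that perturbative problem in dimension three.

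We first describe the operators. Let $\Gamma\subset\R^3$ be a lattice, with dual lattice $\Gamma^*$, and put $\T=\R^3/\Gamma$. For $\rho\geq0$, let $\cA_\rho$ be the Banach algebra of functions on $\T$ with
\[
\|f\|_\rho=\sum_{m\in\Gamma^*}|\widehat f(m)|e^{\rho|m|}<\infty .
\]
It contains the periodic functions that are holomorphic and bounded in a strip $|\mathrm{Im}\,x|<\rho'$, $\rho'>\rho$. The norm of a vector or a matrix is the sum of the norms of its entries. We write $\langle f\rangle$ for the mean over $\T$ and $D=-i\nabla$. The dot product on $\C^3$ is bilinear, and $|\cdot|$ is the Hermitian norm.

When $A=(a^{jl})$ is a symmetric matrix, and $A$, $b$, $c$ have complex entries in $\cA_\rho$, we put
\begin{equation}\label{L}
L=\sum_{j,l=1}^3a^{jl}(x)D_jD_l+b(x)\cdot D+c(x),\qquad L(k)=e^{-ik\cdot x}Le^{ik\cdot x}.
\end{equation}
Here $k\in\C^3$, and $L(k)$ acts on $C^\infty(\T)$. The selfadjoint operators that we consider are
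\begin{equation}\label{P}
P=\varrho^{-1}\bigl((D-\mathbf a)\cdot e^{\phi}A\,(D-\mathbf a)+V\bigr)\quad\text{in }L^2(\R^3,\varrho\,dx),
\end{equation}
where $A,\phi,\mathbf a,V,\varrho$ are real on $\R^3$, with entries in $\cA_\rho$, and $\varrho>0$.

\begin{theo}\label{T1}
Let $\rho>0$, and let $A_0$ be a real positive definite matrix. There exists $\kappa_0=\kappa_0(\Gamma,\rho,A_0)>0$ such that the following holds whenever $\|A-A_0\|_\rho\leq\kappa_0$.
\begin{enumerate}
\item[(i)] For all $b$ and $c$ in {\rm(\ref{L})}, there exists $k\in\C^3$ such that $L(k)$ is injective.
\item[(ii)] If $A$ is real, then for all $\phi,\mathbf a,V,\varrho$ in {\rm(\ref{P})}, the spectrum of $P$ is purely absolutely continuous.
\end{enumerate}
\end{theo}

In particular, (ii) applies to the Laplace--Beltrami operator of every periodic metric with $(g^{jl})=e^\phi A$. It also applies to acoustic media of arbitrary contrast and weak anisotropy.

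The second result concerns anisotropic photonic crystals. Let the permittivity and the permeability be
\[
\varepsilon=e^{\phi_1}A^1,\qquad \mu=e^{\phi_2}A^2,
\]
with real $\phi_j$ and real symmetric $A^j$, all with entries in $\cA_\rho$. The Maxwell operator
\[
\mathcal M=\varepsilon^{-1}\curl\mu^{-1}\mathrm{curl}
\]
is selfadjoint in the subspace of $L^2(\R^3,\varepsilon\,dx;\C^3)$ defined by $\dv\varepsilon E=0$.

\begin{theo}\label{T2}
Let $\rho>0$, and let $A^1_0$, $A^2_0$ be real positive definite matrices that are not proportional. There exists $\kappa_0=\kappa_0(\Gamma,\rho,A_0^1,A_0^2)>0$ such that if $\|A^j-A^j_0\|_\rho\leq\kappa_0$, $j=1,2$, then for all $\phi_1,\phi_2$ the spectrum of $\mathcal M$ is purely absolutely continuous.
\end{theo}

\Remark These results do not prove the full conjecture. We use analyticity, the smallness of $A-A_0$, and the dimension, which enters in Lemma~\ref{measure}. We make no claim without these assumptions, nor for the Maxwell operator when $A_0^1$ and $A_0^2$ are proportional.

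\medskip
The main idea comes from the work of Hitrik, Sj\"ostrand, and V\~u Ng\d{o}c~\cite{HSV} on non-selfadjoint operators in dimension two. There the Hilbert space is deformed by an exponential weight in phase space, so that the operator becomes elliptic away from some Diophantine invariant tori and takes a normal form near them. The quasimodes attached to the tori then account for the whole spectrum in a window. That work builds on Melin and Sj\"ostrand~\cite{MeSj}, who constructed complex invariant tori in dimension two without meeting small divisors.

We apply this idea to Thomas's operator $L(\theta+i\lambda\eta)$, with $\theta,\eta\in\R^3$ and $\lambda\to\infty$. When $A=I$, its principal symbol $(\xi+i\eta)^2$ vanishes on a circle of real $\xi$. We therefore need a complex torus for {\em every} point of a closed curve, and in dimension three small divisors do appear. However, the frequency $\omega$ of a torus is complex, so a resonance $\omega\cdot m=0$ has real codimension two. For most $\eta$ the whole curve avoids all resonances, and the family of tori has no gaps.

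Our KAM iteration is that of Kolmogorov~\cite{Ko}, carried out in configuration space (compare~\cite{SZ}) and with Lipschitz parameters (compare~\cite{Po}). KAM theory with complex frequencies has been studied for twist maps in~\cite{CMS}. Instead of the FBI transform and the Fourier integral operators of~\cite{HSV}, we use an elementary expansion in deformed plane waves.

The paper has five more sections.

Section 2 constructs the complex tori.

Section 3 selects the vector $\eta$.

Section 4 builds approximate Bloch waves near the characteristic curve.

Section 5 introduces the deformed norms and proves Theorem~\ref{T1}.

Section 6 applies the resulting estimate to the Maxwell operator.

\section{The normal form along a complex torus}

Throughout, $\kappa>0$ is a small number with $\|A-A_0\|_\rho\leq\kappa$. Unless stated otherwise, constants denoted by $C$ are independent of $\kappa$, of the lower order terms, and of the large parameter $\lambda$. Constants $C_L$ may depend on all the coefficients, but not on $\lambda$. Until the statement of Proposition~\ref{waves} we assume that $A_0=I$ and $\rho\leq1$. This is achieved by a linear change of variables, which changes the lattice and multiplies $\rho$ and $\kappa$ by fixed factors.

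Given $R,\gamma>0$, let
\[
\Omega_\gamma=\{\omega\in\C^3;\ |\omega|\leq R,\ \ |\omega\cdot m|\geq\gamma|m|^{-3}\text{ for }0\neq m\in\Gamma^*\}.
\]
Let $\mathfrak B$ be the Banach algebra of Lipschitz functions on $\Omega_\gamma$. Its norm $\lip{\cdot}$ is the sum of the supremum and the Lipschitz constant. Let $\cB_\sigma$ be the Banach algebra of functions $f(x,\omega)$ with
\[
\lip f_\sigma=\sum_m\lip{\widehat f(m)}e^{\sigma|m|}<\infty.
\]
Write $\partial_\omega=\omega\cdot\nabla$, and let $\partial_\omega^{-1}f$ be the solution of mean zero of $\partial_\omega g=f-\langle f\rangle$. Since $\lip{(\omega\cdot m)^{-1}}\leq C|m|^7$, we have for $0<\delta<\sigma$,
\begin{equation}\label{loss}
\lip{\nabla f}_{\sigma-\delta}\leq C\delta^{-1}\lip f_\sigma,\qquad
\lip{\partial_\omega^{-1}f}_{\sigma-\delta}\leq C\delta^{-7}\lip f_\sigma .
\end{equation}
If $Y$ is a vector with $\lip Y_\sigma\leq\delta$, then expanding $f(x+Y)=\sum\widehat f(m)e^{im\cdot x}e^{im\cdot Y}$ gives
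\begin{equation}\label{comp}
\begin{split}
\lip{f\circ(\id+Y)}_\sigma&\leq\lip f_{\sigma+\delta},\\
\lip{f\circ(\id+Y)-f}_\sigma&\leq C\delta^{-1}\lip f_{\sigma+2\delta}\lip Y_\sigma,\\
\lip{f\circ(\id+Y)-f-Y\cdot\nabla f}_\sigma&\leq C\delta^{-2}\lip f_{\sigma+2\delta}\lip Y_\sigma^2 .
\end{split}
\end{equation}

A prime will denote the Jacobian matrix. For a symmetric matrix $G$, put $\Phi^*G=\Phi'^T(G\circ\Phi)\Phi'$. We look for a complex change of variables $\Phi$ such that $\Phi^*(A^{-1})\,\omega$ is independent of $x$.

\begin{lemma}\label{step}
There exist $C,N$, depending only on $\Gamma,R,\gamma$, with the following property. Let $0<\delta<\sigma\leq1$, let $G$ be symmetric with $\lip{G-I}_\sigma\leq1/4$, let $\zeta\in\mathfrak B^3$, and put $r=\lip{G\omega-\zeta}_\sigma$. If $C\delta^{-N}r\leq1$, there exist $Y$ and $\widetilde\zeta\in\mathfrak B^3$ such that, with $\widetilde G=(\id+Y)^*G$,
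\begin{gather*}
\delta^{-1}\lip Y_{\sigma-\delta}+\lip{\widetilde\zeta-\zeta}+\lip{\widetilde G-G}_{\sigma-\delta}\leq C\delta^{-N}r,\\
\lip{\widetilde G\omega-\widetilde\zeta}_{\sigma-\delta}\leq C\delta^{-N}r^2 .
\end{gather*}
\end{lemma}

\begin{proof}
Put $\cE=G\omega-\zeta$. The part of $\widetilde G-G$ that is linear in $Y$ equals $Y'^TG+GY'+(Y\cdot\nabla)G$. Hence
\begin{equation}\label{lin}
\widetilde G\omega=\zeta+\cE+\nabla(\zeta\cdot Y)+G\partial_\omega Y+Y'^T\cE+(Y\cdot\nabla)\cE+Q,
\end{equation}
where, by (\ref{comp}),
\[
\lip Q_{\sigma-\delta}\leq C\delta^{-2}\bigl(\lip Y_{\sigma-\delta}+\lip{Y'}_{\sigma-\delta}\bigr)^2
\]
provided that the sum in parentheses is at most $\delta/2$. Both $G$ and $\langle G^{-1}\rangle$ are invertible by a Neumann series. Define
\begin{gather*}
s=-\tfrac12\partial_\omega^{-1}(\omega\cdot\cE),\qquad
\alpha=\langle G^{-1}\rangle^{-1}\langle G^{-1}(\cE+\nabla s)\rangle,\\
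Y=\partial_\omega^{-1}\bigl(G^{-1}(\alpha-\cE-\nabla s)\bigr),\qquad\widetilde\zeta=\zeta+\alpha .
\end{gather*}
The choice of $\alpha$ ensures that $G\partial_\omega Y=\alpha-\cE-\nabla s$. Using $\zeta=G\omega-\cE$ and the symmetry of $G$, we get
\[
\partial_\omega(\zeta\cdot Y-s)=\omega\cdot\alpha-\omega\cdot\cE-2\partial_\omega s-\cE\cdot\partial_\omega Y
=\omega\cdot(\alpha-\langle\cE\rangle)-\cE\cdot\partial_\omega Y .
\]
Thus $\zeta\cdot Y-s=-\partial_\omega^{-1}(\cE\cdot\partial_\omega Y)$, and (\ref{lin}) becomes
\[
\widetilde G\omega-\widetilde\zeta=-\nabla\partial_\omega^{-1}(\cE\cdot\partial_\omega Y)+Y'^T\cE+(Y\cdot\nabla)\cE+Q .
\]
Apply (\ref{loss}) a fixed number of times, each time with a loss of width $\delta/8$. This bounds $\alpha$, $Y$, and $Y'$ by $r$ times a fixed power of $1/\delta$. It bounds each term on the right of the last formula by $r^2$ times such a power. The bound on $\widetilde G-G$ follows from (\ref{comp}).
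\end{proof}

We iterate the lemma, starting from $G_0=A^{-1}$, $\zeta_0=\omega$, $\sigma_0=\rho$, and taking $\delta_j=2^{-j-2}\rho$, $\sigma_{j+1}=\sigma_j-\delta_j$. The errors satisfy $r_0\leq C\kappa$ and $r_{j+1}\leq C2^{Nj}r_j^2$. If $\kappa$ is small, induction gives
\[
r_j\leq2^{-(N+1)j}r_0,\qquad\sum_j\delta_j^{-N}r_j\leq C\kappa,
\]
so the hypotheses of the lemma hold at every step, and $\zeta_j$ converges in $\mathfrak B^3$ to some $\zeta$.

We have $G_j=(\id+u_j)^*G_0$, where $u_0=0$ and $u_{j+1}=Y_j+u_j\circ(\id+Y_j)$. By (\ref{comp}),
\[
\lip{u_{j+1}}_{\sigma_{j+1}}\leq\lip{u_j}_{\sigma_j}+\lip{Y_j}_{\sigma_{j+1}},\qquad
\lip{u_{j+1}-u_j}_{\rho/4}\leq C\lip{Y_j}_{\sigma_{j+1}} .
\]
Therefore $u_j\to u$ in $\cB_{\rho/4}^3$, and $\Phi=\id+u$ satisfies $\Phi^*(A^{-1})\,\omega=\zeta$.

The equation $v=-u\circ(\id+v)$ is solved by contraction in a ball of radius $C\kappa$ in $\cB^3_{\rho/8}$. Then $\Psi=\id+v$ satisfies $\Phi\circ\Psi=\id$. Evaluating the identity for $\Phi$ at $\Psi(x)$, we obtain the following result.

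\begin{prop}\label{kam}
If $\kappa$ is small enough, depending on $\Gamma,\rho,R,\gamma$, there exist $\Phi=\id+u$, $\Psi=\id+v$, and $\zeta=\zeta(\omega)$, such that $\Phi\circ\Psi=\id$,
\[
\lip u_{\rho/4}+\lip v_{\rho/8}+\lip{\zeta-\omega}\leq C\kappa,
\]
and $\Psi'A\Psi'^T\zeta=\omega$ for $\omega\in\Omega_\gamma$. Consequently $\varphi_0=\zeta\cdot\Psi$ satisfies, for every holomorphic function $g$,
\begin{equation}\label{HJ}
A\nabla\varphi_0\cdot\nabla\varphi_0=\zeta\cdot\omega,\qquad
A\nabla\varphi_0\cdot\nabla(g\circ\Psi)=(\partial_\omega g)\circ\Psi .
\end{equation}
\end{prop}

\Remark The graph of $d\varphi_0$ is a complex Lagrangian torus, invariant under the Hamilton field of $A\xi\cdot\xi$. In the coordinates $\Psi$ this field is $2\partial_\omega$. The vector $\zeta$ is the action of the torus and $\zeta\cdot\omega$ is its energy.

\section{The Diophantine condition along the characteristic circle}

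Fix a compact set $K\subset\R^3\setminus\{0\}$ of positive measure $|K|$, and take $R=2+2\max_K|\eta|$. Extend each real component of $\zeta(\omega)-\omega$ from $\Omega_\gamma$ to $\C^3$, keeping its supremum and its Lipschitz constant. The extended map $\omega\mapsto\zeta$ is a bijection of $\C^3$. Its inverse has the form
\[
\omega=\zeta+h(\zeta),\qquad\kappa':=\sup|h|+\mathrm{Lip}\,h\leq C\kappa .
\]
The tori of zero energy correspond to points of
\[
Z=\{\zeta\in\C^3;\ |\zeta|\leq R-1,\ \ \mathrm{Im}\,\zeta\in K,\ \ \zeta\cdot(\zeta+h(\zeta))=0\}.
\]
Call $\eta\in K$ {\em good} if $\zeta+h(\zeta)\in\Omega_\gamma$ for every $\zeta\in Z$ with $\mathrm{Im}\,\zeta=\eta$.

\begin{lemma}\label{measure}
There is a constant $C_K\geq1$, depending only on $K$ and $\Gamma$, such that if $\gamma,\kappa'\leq1/C_K$, then the set of $\eta\in K$ that are not good has outer measure at most $C_K\gamma$.
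\end{lemma}

\begin{proof}
All constants in this proof depend only on $K$ and $\Gamma$. Fix $0\neq m\in\Gamma^*$, put $\delta=\gamma|m|^{-4}$, and let
\[
Z_m=\{\zeta\in Z;\ |(\zeta+h(\zeta))\cdot m|<\delta|m|\}.
\]
Use real orthonormal coordinates whose third axis is parallel to $m$, and put $\zeta_\pm=\zeta_1\pm i\zeta_2$. On $Z_m$ we have
\begin{equation}\label{two}
|\zeta_3+h_3(\zeta)|<\delta,\qquad\zeta_+\zeta_-=-\zeta_3^2-\zeta\cdot h(\zeta).
\end{equation}
Let $r_K=\min_K|\eta|$. Since $|\zeta|\geq r_K$ and $|\zeta_3|\leq\delta+\kappa'\leq r_K/2$, one of $|\zeta_\pm|$ is at least $r_K/2$.

Consider two points $\zeta,\widetilde\zeta$ in the part of $Z_m$ where $|\zeta_+|\geq r_K/2$. By (\ref{two}),
\begin{align*}
|\zeta_3-\widetilde\zeta_3|&\leq2\delta+\kappa'|\zeta-\widetilde\zeta|,\\
|\zeta_--\widetilde\zeta_-|&\leq C\bigl(|\zeta_+-\widetilde\zeta_+|+|\zeta_3-\widetilde\zeta_3|+\kappa'|\zeta-\widetilde\zeta|\bigr).
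\end{align*}
For small $\kappa'$ this gives $|\zeta-\widetilde\zeta|\leq C(|\zeta_+-\widetilde\zeta_+|+\delta)$. As $\zeta_+$ lies in a bounded subset of $\C$, this part of $Z_m$ is covered by $C\delta^{-2}$ balls of radius $C\delta$. The same holds for the part where $|\zeta_-|\geq r_K/2$.

It follows that $\mathrm{Im}\,Z_m\subset\R^3$ has outer measure at most $C\delta^{-2}\delta^3=C\gamma|m|^{-4}$. Every $\eta$ that is not good lies in one of these sets, and $\sum_{m\neq0}|m|^{-4}<\infty$.
\end{proof}

\Remark In dimension $d$, a resonance cuts the zero energy set along a set of real dimension $2d-4$. The argument needs $2d-4<d$.

\medskip
Now fix $\gamma\leq1/C_K$ with $C_K\gamma\leq|K|/3$, and only then take $\kappa$ small. For $\eta\in K$, let $S_\eta$ be the circle of real unit vectors $\tau\perp\eta$, and let $\Pi_\tau$ be the real plane spanned by $\tau$ and $\eta$. For $\lambda>0$ we parametrize $\Pi_\tau$ by $t\in\C$, setting
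\begin{equation}\label{coord}
\xi=(\lambda|\eta|+\mathrm{Re}\,t)\,\tau+(\mathrm{Im}\,t)\frac{\eta}{|\eta|},\quad\text{so that}\quad
(\xi+i\lambda\eta)^2=2\lambda|\eta|t+|t|^2 .
\end{equation}
With $\lambda=1$ and $\zeta=\xi+i\eta$, the zero energy condition reads
\[
t=-\frac{|t|^2+\zeta\cdot h(\zeta)}{2|\eta|}.
\]
The right hand side is a contraction of a disc $|t|\leq C\kappa$, and it is Lipschitz in $\tau$. Its fixed point gives a point of $Z$ with imaginary part $\eta$. We have proved:

\begin{prop}\label{circle}
Let $\kappa$ be small. For all $\eta\in K$ outside a set of outer measure at most $|K|/3$, there exist maps
\[
S_\eta\ni\tau\mapsto\xi_0(\tau)\in\Pi_\tau,\qquad S_\eta\ni\tau\mapsto\omega(\tau)\in\Omega_\gamma,
\]
with Lipschitz constants at most $C$, such that
\begin{gather*}
\zeta(\omega(\tau))=\xi_0(\tau)+i\eta,\qquad\zeta(\omega(\tau))\cdot\omega(\tau)=0,\\
\bigl|\xi_0(\tau)-|\eta|\tau\bigr|+\bigl|\omega(\tau)-|\eta|\tau-i\eta\bigr|\leq C\kappa .
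\end{gather*}
\end{prop}

\section{The transport equation and approximate Bloch waves}

For a phase $\varphi$ with periodic gradient, put
\begin{equation}\label{q}
q[\varphi]=e^{-i\varphi}Le^{i\varphi}=A\nabla\varphi\cdot\nabla\varphi-i\,\mathrm{tr}(A\nabla^2\varphi)+b\cdot\nabla\varphi+c .
\end{equation}
With $\varphi_0$ as in Proposition~\ref{kam}, define
\[
f=b\cdot\nabla\varphi_0-i\,\mathrm{tr}(A\nabla^2\varphi_0),\qquad
\beta=\langle f\circ\Phi\rangle,\qquad g=-\tfrac12\partial_\omega^{-1}(f\circ\Phi).
\]
By (\ref{loss}) and (\ref{comp}), we have $\lip\beta+\lip{g\circ\Psi}_{\rho/16}\leq C_L$.

Take $\eta$ as in Proposition~\ref{circle}, and evaluate these functions at $\omega=\omega(\tau)$. The real linear map $\Pi_\tau\ni\xi\mapsto\omega(\tau)\cdot\xi\in\C$ is within $C\kappa$ of $|\eta|$ times an isometry. Hence there is a unique {\em real} vector $\xi_1(\tau)\in\Pi_\tau$ with
\[
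2\omega(\tau)\cdot\xi_1(\tau)=-\beta .
\]
Its size and its Lipschitz constant in $\tau$ are at most $C_L$. Put $\varphi_1=\xi_1\cdot\Psi+g\circ\Psi$. By (\ref{HJ}),
\[
A\nabla\varphi_0\cdot\nabla\varphi_0=0,\qquad
2A\nabla\varphi_0\cdot\nabla\varphi_1=2\omega\cdot\xi_1+\beta-f=-f .
\]
So $q[\lambda\varphi_0+\varphi_1]=q[\varphi_1]$, and with $\sigma=\rho/32$,
\begin{equation}\label{null}
\|q[\lambda\varphi_0+\varphi_1]\|_\sigma\leq C_L .
\end{equation}

We have $\lambda\varphi_0+\varphi_1=(\xi^*(\tau)+i\lambda\eta)\cdot x+\psi^\tau$, where
\[
\xi^*(\tau)=\lambda\xi_0(\tau)+\xi_1(\tau)\in\Pi_\tau,\qquad
\psi^\tau=(\xi^*(\tau)+i\lambda\eta)\cdot v+g\circ\Psi .
\]
The function $\psi^\tau$ is periodic. Its norm in $\cA_{2\sigma}$ and its Lipschitz constant in $\tau$ are at most $C\kappa\lambda+C_L$. We take $\lambda$ so large that $C_L\leq\kappa\lambda$. Let $\Sigma$ be the closed curve traced by $\xi^*(\tau)$.

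Now let $\xi\in\R^3$ be within distance $\lambda|\eta|/2$ of the circle $\lambda|\eta|S_\eta$. Then $\xi$ has the form (\ref{coord}) for a unique pair $(\tau,t)$ with $|t|\leq\lambda|\eta|/2$, and the map $\xi\mapsto\tau$ has Lipschitz constant at most $C/\lambda$. With $\xi^*=\xi^*(\tau)$, put
\[
\psi_\xi=\psi^\tau,\qquad\nu_\xi=(\xi+i\lambda\eta)^2-(\xi^*+i\lambda\eta)^2 .
\]
The coordinate $t^*$ of $\xi^*$ satisfies $|t^*|\leq C\kappa\lambda\leq\lambda|\eta|/2$, so (\ref{coord}) gives
\[
|\nu_\xi|\geq(2\lambda|\eta|-|t|-|t^*|)\,|t-t^*|\geq\lambda|\eta|\,|\xi-\xi^*| .
\]
On the other hand, by (\ref{q}),
\begin{multline*}
q[(\xi+i\lambda\eta)\cdot x+\psi_\xi]-q[\lambda\varphi_0+\varphi_1]-\nu_\xi\\
=(\xi-\xi^*)\cdot\bigl((A-I)(\xi+\xi^*+2i\lambda\eta)+2A\nabla\psi^\tau+b\bigr).
\end{multline*}
The norm of the right hand side in $\cA_\sigma$ is at most $C\kappa\lambda|\xi-\xi^*|\leq C\kappa|\nu_\xi|$.

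We combine this with (\ref{null}) and return to a general $A_0$, decreasing $\sigma$ by a fixed factor. The circle then becomes the ellipse
\[
\cC_\eta=\{\xi\in\R^3;\ A_0(\xi+i\eta)\cdot(\xi+i\eta)=0\}.
\]

\begin{prop}\label{waves}
Given $\Gamma,\rho,A_0,K$, there exist $\sigma\in(0,\rho/2]$ and $c_0,\kappa_0,C>0$ with the following property. Let $\|A-A_0\|_\rho\leq\kappa\leq\kappa_0$, and let $\eta\in K$ lie outside a set of outer measure at most $|K|/3$, which depends only on $A$. Let $b,c$ have entries in $\cA_\rho$, and let $\lambda$ be large.

Then there is a closed curve $\Sigma\subset\R^3$ of length at most $C\lambda$, within distance $C\kappa\lambda$ of $\lambda\cC_\eta$. For $\dist(\xi,\lambda\cC_\eta)\leq c_0\lambda$, there are $\psi_\xi\in\cA_{2\sigma}$ and $\nu_\xi\in\C$ such that
\begin{gather}
\|\psi_\xi\|_{2\sigma}\leq C\kappa\lambda,\qquad\|\psi_\xi-\psi_{\xi'}\|_{2\sigma}\leq C\kappa|\xi-\xi'|,\label{w1}\\
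|\nu_\xi|\geq\frac{\lambda}{C}\,\dist(\xi,\Sigma),\qquad
\|q[(\xi+i\lambda\eta)\cdot x+\psi_\xi]-\nu_\xi\|_\sigma\leq C\kappa|\nu_\xi|+C_L .\label{w2}
\end{gather}
The objects $\Sigma$, $\psi_\xi$, $\nu_\xi$ do not depend on $c$.
\end{prop}

\section{The deformed norms and the global estimate}

The factors $e^{i\psi_\xi}$ may be exponentially large or small in $\lambda$, so we shall not estimate them in $L^2$. Instead we use the waves themselves to define the norm. Call a weight $w:\Gamma^*\to(0,\infty)$ {\em admissible} if
\[
w_n\leq(1+|n-m|)^2w_m,\qquad m,n\in\Gamma^*.
\]

\begin{lemma}\label{basis}
There exist $\kappa_1,C_0>0$, depending only on $\sigma$ and $\Gamma$, with the following property. Let $\psi_m\in\cA_\sigma$, $m\in\Gamma^*$, vanish for all but finitely many $m$, and assume that $\|\psi_m-\psi_n\|_\sigma\leq\kappa_1|m-n|$. Put $e_m=e^{i(m\cdot x+\psi_m)}$.

Then every $u\in C^\infty(\T)$ has a unique expansion $u=\sum u_me_m$ with rapidly decreasing coefficients. If we set $\tn u_w=\sum w_m|u_m|$, then for every admissible $w$,
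\begin{equation}\label{mult}
\tn{fe_m}_w\leq C_0\|f\|_\sigma\,w_m,\qquad f\in\cA_\sigma .
\end{equation}
\end{lemma}

\begin{proof}
Take $\kappa_1\leq\sigma/2$. The number $\langle fe_m/e_n\rangle$ is the Fourier coefficient of $fe^{i(\psi_m-\psi_n)}$ at $n-m$. Since $\cA_\sigma$ is a Banach algebra,
\begin{equation}\label{decay}
|\langle fe_m/e_n\rangle|\leq\|f\|_\sigma e^{\kappa_1|n-m|}e^{-\sigma|n-m|}\leq\|f\|_\sigma e^{-\sigma|n-m|/2}.
\end{equation}
The matrix $\mathcal G_{nm}=\langle e_m/e_n\rangle$ has diagonal entries equal to $1$. For $n\neq m$, the same argument applied to $e^{i(\psi_m-\psi_n)}-1$ gives
\[
|\mathcal G_{nm}|\leq\kappa_1|n-m|e^{-\sigma|n-m|/2}.
\]
Summing over columns, we see that for small $\kappa_1$ we have $\|\mathcal G-I\|\leq1/2$ on $\ell^1(w)$, for all admissible $w$.

Define $F:\ell^1\to\cA_0$ by $F(u_m)=\sum u_me_m$, and $T:\cA_0\to\ell^1$ by $Tu=(\langle u/e_n\rangle)_n$. Then $TF=\mathcal G$, so $F$ is injective. As $F$ differs from the inverse Fourier transform by an operator of finite rank, it is bijective, and $F^{-1}=\mathcal G^{-1}T$. Now (\ref{mult}) follows from (\ref{decay}).

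Finally, let $u$ be smooth. Subtracting the finitely many terms $u_me_m$ with $\psi_m\neq0$ leaves an ordinary Fourier series of a smooth function. Hence the $u_m$ decrease rapidly.
\end{proof}

In view of section 6, we treat $J$ operators $L^j$ at the same time, where $J=1$ or $2$. Their leading coefficients satisfy $\|A^j-A_0^j\|_\rho\leq\kappa$. When $J=2$ we assume that $A_0^1$ and $A_0^2$ are not proportional. The conics $A_0^j\zeta\cdot\zeta=0$ are then irreducible and distinct, so their common zeros in $\C^3$ lie on at most four complex lines through $0$. The imaginary parts of these zeros lie in at most four real planes.

Let $K$ be a closed ball that avoids $0$ and, when $J=2$, these planes. Decrease $c_0$ in Proposition~\ref{waves} so that, when $J=2$, the ellipses $\cC^1_\eta$ and $\cC^2_\eta$ are at distance at least $3c_0$ for all $\eta\in K$. Choose $\eta\in K$ outside the $J$ exceptional sets. For large $\lambda$ we get curves $\Sigma^j$ and families $\psi^j_\xi,\nu^j_\xi$, with a common $\sigma$.

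The $\delta$-neighborhood of $\Sigma^j$ has volume at most $C\lambda\delta^2$, when $\delta\leq1$. If $\delta$ is a small multiple of $\lambda^{-1/2}$, these neighborhoods cannot cover $\R^3/\Gamma^*$. We can thus choose $\theta\in\R^3$ such that $\Gamma^*+\theta$ avoids them. Put
\[
k=\theta+i\lambda\eta,\qquad\zeta_m=m+k,\qquad d^j_m=\dist(m+\theta,\Sigma^j).
\]
Then
\begin{equation}\label{d}
|\zeta_m|\geq\frac\lambda C,\qquad\frac{\lambda^{-1/2}}C\leq d^j_m\leq C|\zeta_m|,\qquad
d^1_m+d^2_m\geq\frac\lambda C\ \text{ if }J=2 .
\end{equation}

Let $\chi$ be a Lipschitz function equal to $1$ on $[0,1/2]$ and to $0$ on $[1,\infty)$, and define
\[
\psi_m=\sum_{j=1}^J\chi\Bigl(\frac{\dist(m+\theta,\lambda\cC^j_\eta)}{c_0\lambda}\Bigr)\psi^j_{m+\theta}.
\]
Only finitely many $\psi_m$ are nonzero, and (\ref{w1}) gives
\begin{equation}\label{psi}
\|\psi_m\|_{2\sigma}\leq C\kappa\lambda,\qquad\|\psi_m-\psi_n\|_{2\sigma}\leq C\kappa|m-n| .
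\end{equation}
So Lemma~\ref{basis} applies when $\kappa$ is small.

Fix $j$, and omit it from the notation for the moment. We have
\[
L(k)e_m=q_me_m,\qquad q_m=q[\zeta_m\cdot x+\psi_m].
\]
There are two cases.

If $\dist(m+\theta,\lambda\cC_\eta)\leq c_0\lambda/2$, then $\psi_m=\psi_{m+\theta}$ and $|\zeta_m|\leq C\lambda$. We put $\nu_m=\nu_{m+\theta}$. By (\ref{w2}) and (\ref{d}),
\[
|\nu_m|\geq\frac{|\zeta_m|d_m}{C}\geq\frac{\lambda^{1/2}}{C},\qquad
\|q_m-\nu_m\|_\sigma\leq(C\kappa+C_L\lambda^{-1/2})|\nu_m| .
\]

Otherwise we put $\nu_m=A_0\zeta_m\cdot\zeta_m$. By homogeneity and compactness, $|\nu_m|\geq|\zeta_m|^2/C\geq|\zeta_m|d_m/C$. From (\ref{q}) and (\ref{psi}) we get
\[
\|q_m-\nu_m\|_\sigma\leq C\kappa|\zeta_m|^2+C_L|\zeta_m|\leq(C\kappa+C_L\lambda^{-1})|\nu_m| .
\]

Taking first $\kappa$ small and then $\lambda$ large, we obtain $\|q_m-\nu_m\|_\sigma\leq|\nu_m|/(2C_0)$ for all $m$. For $u\in C^\infty(\T)$ we have
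\[
L(k)u=\sum u_m\nu_me_m+\sum u_m(q_m-\nu_m)e_m ,
\]
and (\ref{mult}) gives $\tn{L(k)u}_w\geq\frac12\sum w_m|\nu_m||u_m|$. This is our main estimate, which we record with products of weights understood pointwise.

\begin{prop}\label{main}
Let $\kappa$ be small enough, depending only on $\Gamma$, $\rho$, and the matrices $A_0^j$. For large $\lambda$, let $k$ and $e_m$ be as above. They do not depend on the zero order coefficients $c^j$. For each choice of $c^j\in\cA_\rho$, if $\lambda$ is large enough, then
\begin{equation}\label{est}
\tn u_{|\zeta|d^jw}\leq C\,\tn{L^j(k)u}_w,\qquad1\leq j\leq J,
\end{equation}
for all $u\in C^\infty(\T)$ and all admissible $w$.
\end{prop}

Taking $J=1$ and $w=1$ proves part (i) of Theorem~\ref{T1}. For part (ii) we use the following standard form of Thomas's argument; see~\cite{Th},~\cite[Chapter 4]{Ku1},~\cite{FS}.

\medskip\noindent{\bf Thomas's criterion.} {\em Let $\mathcal L$ be an elliptic differential operator or system with smooth periodic coefficients, selfadjoint in an $L^2$ space with a smooth positive periodic weight. Then $\mathcal L$ has no singular continuous spectrum. If $z$ is an eigenvalue of $\mathcal L$, then $\mathcal L(k)-z$ has a nonzero smooth periodic null solution for every $k\in\C^3$.}

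\medskip
For $z\in\R$, the operator $L=e^{-\phi}\varrho\,(P-z)$ has the form (\ref{L}), with leading matrix $A$ and lower order coefficients in $\cA_{\rho/2}$. By part (i), applied with $\rho/2$ in place of $\rho$, the operator $P(k)-z$ is injective for some $k$. The required bound on $A-A_0$ does not depend on $z$. So $P$ has no eigenvalues, and Theorem~\ref{T1} is proved.

\section{The Maxwell operator: the birefringent case}

Consider the elliptic system
\[
\mathcal L=\varepsilon^{-1}\curl\mu^{-1}\mathrm{curl}-\nabla\,\dv\varepsilon .
\]
It is the selfadjoint operator in $L^2(\R^3,\varepsilon\,dx;\C^3)$ associated with the form
\[
\int\bigl(\mu^{-1}\curl E\cdot\overline{\curl E}+|\dv\varepsilon E|^2\bigr)\,dx .
\]
The subspace $\dv\varepsilon E=0$, which is the orthogonal complement of the gradients, reduces $\mathcal L$, and there $\mathcal L=\mathcal M$. By Thomas's criterion, it suffices to find, for each $z\in\R$, a vector $k$ such that $\mathcal L(k)-z$ is injective.

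We apply Proposition~\ref{main}, with $\rho/2$ in place of $\rho$, to
\[
L^1=e^{-\phi_1}D\cdot\varepsilon D,\qquad L^2=e^{-\phi_2}D\cdot\mu D .
\]
Write $\cD=D+k$, and let $E$ be a smooth periodic solution of $(\mathcal L(k)-z)E=0$, that is,
\[
-\cD\times\mu^{-1}(\cD\times E)+\varepsilon\cD s=z\varepsilon E,\qquad s=\cD\cdot\varepsilon E .
\]
Taking the divergence, we get $(L^1(k)-ze^{-\phi_1})s=0$. Since (\ref{est}) holds with any zero order coefficient, $s=0$ when $\lambda$ is large. With $H=\mu^{-1}\cD\times E$, we then have
\begin{equation}\label{max}
\cD\times E=\mu H,\qquad\cD\times H=-z\varepsilon E,\qquad\cD\cdot\varepsilon E=\cD\cdot\mu H=0 .
\end{equation}
We shall reduce this system to the two scalar operators. The deformed norms are extended to vector fields componentwise.

\begin{lemma}\label{hodge}
If $\kappa$ is small, every smooth periodic vector field $E$ can be written as $E=\cD f+\widetilde E$, with $f$ smooth and periodic, in such a way that for all admissible $w$,
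\[
\tn{\widetilde E}_{|\zeta|w}\leq C\,\tn{\cD\times E}_w .
\]
\end{lemma}

\begin{proof}
We have $\cD e_m=(\zeta_m+\nabla\psi_m)e_m$. Hence $\cD=\Lambda+\mathcal R$, where $\Lambda e_m=\zeta_me_m$ and $\mathcal R$ has finite rank and smooth range. By (\ref{mult}) and (\ref{psi}),
\begin{equation}\label{R}
\tn{\mathcal Ru}_w\leq C\kappa\lambda\,\tn u_w .
\end{equation}
Define $Q$, from vector fields to functions, by $(QE)_m=|\zeta_m|^{-2}\,\overline{\zeta_m}\cdot E_m$. Then $Q\cD=I+Q\mathcal R$, and $Q\mathcal R$ has norm at most $C\kappa$ for the weight $w=1$. So $Q\cD$ is invertible, and its inverse preserves smoothness.

Put $f=(Q\cD)^{-1}QE$ and $\widetilde E=E-\cD f$. Then $\overline{\zeta_m}\cdot\widetilde E_m=0$ for all $m$, and Lagrange's identity gives $|\zeta_m\times\widetilde E_m|=|\zeta_m||\widetilde E_m|$. Since $\cD\times\widetilde E=\cD\times E$, we get from (\ref{R}),
\[
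\tn{\widetilde E}_{|\zeta|w}\leq C\,\tn{\cD\times E}_w+C\kappa\lambda\,\tn{\widetilde E}_w .
\]
The last term can be absorbed because $|\zeta_m|\geq\lambda/C$.
\end{proof}

We use the weights
\[
w^1=(1+d^2)^{3/4},\qquad w^2=(1+d^1)^{3/4},
\]
where the superscripts on $d$ and $w$ are labels. The weights $w^j$ and $|\zeta|w^j$ are admissible, since $d^j_m$ and $|\zeta_m|$ are $1$-Lipschitz in $m$ and $|\zeta_m|\geq1$. We claim that
\begin{equation}\label{ww}
w^2\leq C\lambda^{-1/4}d^1w^1,\qquad w^2\leq C\lambda^{-1/4}|\zeta|w^1,
\end{equation}
and that the same holds with the labels exchanged. The second bound follows from $d^1\leq C|\zeta|$ and $|\zeta|\geq\lambda/C$. For the first one, (\ref{d}) leaves two cases. If $d^1\geq\lambda/C$, then $w^2/d^1\leq C\lambda^{-1/4}$. If $d^2\geq\lambda/C$, then $w^1\geq\lambda^{3/4}/C$, while $w^2/d^1\leq C\lambda^{1/2}$. This proves the claim.

From now on, $C_L$ may also depend on $z$. By (\ref{mult}), multiplication by $\varepsilon$, $\mu$, or $e^{-\phi_j}$ has norm at most $C_L$ for every admissible weight. By (\ref{R}), $\tn{\cD u}_w\leq C\tn u_{|\zeta|w}$.

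Decompose the field $E$ in (\ref{max}) as in Lemma~\ref{hodge}. Then
\[
\tn{\widetilde E}_{|\zeta|w^1}\leq C\,\tn{\mu H}_{w^1}\leq C_L\tn H_{w^1}.
\]
The divergence condition gives $L^1(k)f=-e^{-\phi_1}\cD\cdot\varepsilon\widetilde E$, so (\ref{est}) yields
\[
\tn f_{|\zeta|d^1w^1}\leq C_L\tn{\widetilde E}_{|\zeta|w^1}\leq C_L\tn H_{w^1}.
\]
Together with (\ref{ww}), these two bounds give
\[
\tn E_{w^2}\leq C\,\tn f_{|\zeta|w^2}+\tn{\widetilde E}_{w^2}\leq C_L\lambda^{-1/4}\tn H_{w^1}.
\]
Exchanging the roles of $(E,\varepsilon)$ and $(H,\mu)$, we get in the same way
\[
\tn H_{w^1}\leq C_L\lambda^{-1/4}\tn E_{w^2}.
\]
Both norms are finite, so $E=0$ when $\lambda$ is large. Thus $\mathcal L(k)-z$ is injective, and Theorem~\ref{T2} follows.

\end{document}
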